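\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathfrak}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vph}{\varphi}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title[Descent to $F_4$]{Automorphic Descent to $F_4$ and the Pole of the Standard $L$-function of $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A pole of an automorphic $L$-function at $s=1$ should mean that the cusp form comes from a smaller group. When the representation of the dual group is prehomogeneous, the smaller group should be the one dual to the stabilizer of a generic vector. Hundley and Shen \cite{HSh} take this expectation as their starting point. They discuss two ways of constructing the lifting, theta kernels and descent, and point out that there is no general reason for either to be functorial.

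For the exterior and symmetric square $L$-functions the lifting is provided by the descent of Ginzburg, Rallis and Soudry \cite{GRS11}, extended to $GSpin$ groups in \cite{HSa}. For the spin $L$-function of $PGSp_6$ the smaller group is $G_2$, and an exceptional theta correspondence is available \cite{GJ}, \cite{GS}. Descent inside exceptional groups was explored by Ginzburg \cite{G14}, \cite{G15}. Hundley and Liu \cite{HL} carried it out from $GL_7$ to $G_2$, obtaining cuspidality and functoriality under local conditions. In each of these functorial liftings the smaller group is of classical type or is $G_2$.

The $27$-dimensional representation $r_{27}$ of $E_6(\C)$ has generic stabilizer $F_4(\C)$. An integral representation of its $L$-function has been known since \cite{G95}, but as far as we know the corresponding representations of $F_4$ have not been constructed. We construct them in this paper. Let $\pi$ be a generic cuspidal representation of the split adjoint group of type $E_6$ over a number field. We prove that
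\begin{quote}
\emph{if $L^S(s,\pi,r_{27})$ has a pole at $s=1$, then $\pi$ is a weak lift of a generic cuspidal representation $\tau$ of $F_4$.}
\end{quote}
No local condition is imposed, and the trace formula is not used. The converse holds when the degree $26$ $L$-function of $\tau$ is nonzero at $1$, as it is for the $\tau$ we construct.

The same construction gives liftings into $F_4$. It applies to certain Eisenstein series on $E_6$, and in combination with the theta correspondence for similitude groups it shows that
\begin{quote}
\emph{every generic cuspidal representation of $PGSp_8$ or $PGSO_8$ has a weak lift to $F_4$,}
\end{quote}
relative to the embeddings $Spin_8(\C)\subset Spin_9(\C)\subset F_4(\C)$.

To obtain $\tau$ we form a residual representation $\Pi$ of $E_8$ from $\pi$, and apply the Fourier coefficient attached to the nilpotent orbit $D_4$. This coefficient, whose stabilizer is $F_4$, is written down in \cite[\S3]{GH}. It integrates over a unipotent group of dimension $84$. The group $F_4$ has $24$ positive roots, and the unramified components of $\Pi$ come from a flag variety of dimension
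$$108=84+24.$$
This is an instance of Ginzburg's dimension equation \cite{G14}, which is used as an empirical test for promising constructions. We show that it actually implies local functoriality: for any split adjoint group and any even orbit, it forces the generic part of the twisted Jacquet module of a degenerate principal series to consist of explicit principal series. This replaces the usual enumeration of double cosets.

The Jacquet module may have other, nongeneric parts, and we do not claim that the Fourier coefficient itself is cuspidal. We remove these parts with a Hecke operator at one place, a device reminiscent of \cite{LV}, and show that what remains is cuspidal by comparing exponents. Our root exchanges are organized by the deformation method of Gomez, Gourevitch and Sahi \cite{GGS}.

The paper is arranged as follows. Section \ref{s:not} defines the Fourier coefficient, and section \ref{s:res} constructs $\Pi$. The general local theorem is proved in section \ref{s:prep} and applied to $E_8$ in section \ref{s:unr}. Sections \ref{s:whit} and \ref{s:cusp} treat the Whittaker coefficient and the constant terms of the descent. The theorem on $E_6$ is deduced in section \ref{s:app}, and the one on $PGSp_8$ and $PGSO_8$ in section \ref{s:sp8}.

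\section{Notation}\label{s:not}

Let $F$ be a number field with adele ring $\A$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Put $[V]=V(F)\backslash V(\A)$. At a finite place, $\varpi$ is a uniformizer and $q=|\varpi|^{-1}$. Parabolic induction is normalized. Automorphic representations are realized on smooth vectors, and a generic one has a nonzero global Whittaker coefficient. A weak lift is one which matches Satake parameters at almost all places.

Lie algebras are written in gothic letters, and a semisimple Lie algebra is identified with its dual by the Killing form $(\ ,\ )$. If $V$ is unipotent and $f$ is orthogonal to $[\f v,\f v]$, put $\psi_f(\exp Y)=\psi((f,Y))$ and
$$\vph^{V,f}(g)=\int_{[V]}\vph(ug)\psi_f(u)^{-1}\,du .$$
Over a $p$-adic field, a subscript $V,f$ denotes $(V,\psi_f)$-coinvariants. This is an exact functor.

Except in section \ref{s:prep}, $G$ is the split group of type $E_8$. It has maximal torus $T$, maximal unipotent subgroup $U$, roots $\Phi$, root vectors $x_\alpha$ and Weyl group $W$. The simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in Bourbaki, and $\rho=\sum\omega_i$. We identify both the characters and the cocharacters of $T$ with the root lattice $X$, in which roots have norm $\la\alpha,\alpha\ra=2$. For $y\in X\otimes\R$, symbols such as $\f g^{y>0}$ denote sums of eigenspaces of $y$.

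Let $P=MN$ be the standard parabolic subgroup with $M$ of type $E_6$. Let $\rho_M$ be half the sum of the positive roots of $M$, and let $f_M=\sum_{i\le6}x_{-\alpha_i}$. In terms of the simple roots, set
$$\lambda=\omega_7+\omega_8=(6,9,12,18,15,12,9,5).$$
Then $\f n=\f g^{\lambda>0}$ has dimension $84$. Put $\beta_0=\alpha_8$, and define three more roots by the following table, which also lists their inner products with some simple roots.
\begin{equation}\label{eq:beta}
\begin{array}{c|rrrrrrr}
&\alpha_1&\alpha_2&\alpha_3&\alpha_4&\alpha_5&\alpha_6&\alpha_8\\ \hline
\beta_1=(11221110)&0&0&1&0&-1&0&-1\\
\beta_2=(11122110)&1&0&-1&0&1&-1&-1\\
\beta_3=(01122210)&-1&0&0&0&0&1&-1
\end{array}
\end{equation}
These three are mutually orthogonal. So $\beta_0,\dots,\beta_3$ is a base of a subsystem $\Phi_0$ of type $D_4$, and half the sum of its positive roots is $5\beta_0+3(\beta_1+\beta_2+\beta_3)=\lambda$. Let $L\supset T$ be the Levi subgroup with roots $\Phi_0$, and put
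$$f=x_{-\beta_0}+x_{-\beta_1}+x_{-\beta_2}+x_{-\beta_3}.$$
This regular nilpotent element of $\f l$ lies in an $\f{sl}_2$-triple $(e,2\lambda,f)$. The centralizer $H\subset M$ of the triple is of type $F_4$ \cite[\S13.1]{Ca}. The \emph{descent} of an automorphic form $\vph$ on $G(\A)$ is the restriction of $\vph^{N,f}$ to $H(\A)$.

Let $\f a_H$ be the orthogonal complement of $\Phi_0$, let $\pr$ be the orthogonal projection onto it, and put $X_H=X\cap\f a_H$ and $\Psi=\Phi\cap\f a_H$. By \eqref{eq:beta}, $\f a_H$ is spanned by $\alpha_2,\alpha_4,\alpha_3+\alpha_5,\alpha_1+\alpha_6$. Thus it is the fixed space of the diagram involution of $E_6$. The system $\Psi$ has type $D_4$ and generates $X_H$, and $\pr X$ is the dual lattice $X_H^*$.

The center $T_H$ of $L$ has cocharacter lattice $X_H$, and is a split maximal torus of $H$. The roots of $M$ have $48$ distinct restrictions to $T_H$, so these are the roots of $H$. For $\alpha\in\Psi$ we have $x_\alpha\in\f h$. Let $B_H=T_HU_H$ with $\f u_H=\f h^{\rho_M>0}$, and let $\rho_H$ be half the sum of the roots in $U_H$. The simple roots of $H$ are the restrictions of $\alpha_2,\alpha_4,\alpha_5,\alpha_6$, in that order.

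The parameter of an unramified character $\chi$ of a split torus is the homomorphism $t:y\mapsto t^y=\chi(y(\varpi))$ on its cocharacter lattice. The derived group of the dual group of $M$ is the simply connected group $E_6(\C)$. Let $F_4(\C)$ be the fixed group of its pinned involution. It has maximal torus
$$T_1=\operatorname{Hom}(X_H^*,\C^\times)\subset\operatorname{Hom}(X,\C^\times),$$
and its roots are the vectors of norms $1$ and $2$ in $X_H^*$. The coroots of $H$ are the vectors of norms $2$ and $4$ in $X_H$. Hence the dual group of $H$ is identified with $F_4(\C)$ by any similarity $\iota$ of $\f a_H$ which carries $\Psi$ onto the $24$ vectors of norm $1$ in $X_H^*$. The element $t\in T_1$ then gives the parameter $y\mapsto t^{\iota(y)}$. Two choices of $\iota$ differ by an element of $\operatorname{Aut}\Psi=W(F_4)$, so Satake parameters do not depend on the choice.

\section{A residual representation of $E_8$}\label{s:res}

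Let $M_0\subset M$ be the standard Levi subgroup with simple roots $\alpha_1,\dots,\alpha_6$, or $\alpha_2,\dots,\alpha_6$, or $\alpha_2,\dots,\alpha_5$. Its type is $E_6$, $D_5$ or $D_4$. Let $\pi$ be a generic cuspidal representation of the adjoint group of $M_0$, pulled back to $M_0(\A)$. Let $S$ be a finite set of places, containing the infinite ones, outside which $\pi$ is unramified. From now on we assume the following.
\begin{itemize}
\item[(P)] In type $E_6$, $L^S(s,\pi,r_{27})$ has a pole at $s=1$. In type $D_5$, the partial $L$-function of degree $10$ has a pole at $s=1$. In type $D_4$, none of the three partial $L$-functions of degree $8$ has a pole at $s=1$.
\end{itemize}

\begin{thm}\label{t:res}
For $v\notin S$, the Satake parameter of $\pi_v$ is conjugate in $E_6(\C)$ to an element $t_v\in T_1$. Any such element satisfies, for roots $x$ of $F_4(\C)$,
\begin{equation}\label{eq:bounds}
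t_v^x\ne q\quad\text{for all }x,\qquad |t_v^x|<q\quad\text{for short }x.
\end{equation}
There is an irreducible square integrable automorphic representation $\Pi$ of $G(\A)$ with the following properties.
\begin{enumerate}
\item For $v\notin S$, $\Pi_v$ is unramified with parameter $t_vq^{-\lambda}$.
\item $\vph^{U,f_M}\neq0$ for some $\vph\in\Pi$.
\item Let $z\in X$ have dominant conjugate $z^+$, and let $\vph_z$ be the constant term of $\vph\in\Pi$ along $\exp\f g^{z>0}$. Then
$\vph_z(z(a)g)=|a|^{\la\rho-\lambda,z^+\ra}\vph_z(g)$ for $a\in\A^\times$.
\end{enumerate}
\end{thm}

\subsection{Restricted roots}
Let $\f a_0$ be the orthogonal complement of the roots of $M_0$. A restricted root $\gamma$ is a nonzero projection of a root to $\f a_0$. The roots lying over $\gamma$ are the weights of a representation $r_\gamma$ of the dual group of $M_0$. Let $\Delta$ be the set of $\gamma$ with $\la\gamma,\lambda\ra=1$ and $\dim r_\gamma\in\{1,10,27\}$. In Bourbaki's coordinates $\lambda=e_6+2e_7+3e_8$, and the three cases are these.

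In type $E_6$ the restricted roots form a system of type $G_2$. Here $\dim r_\gamma$ is $27$ for short $\gamma$ and $1$ for long $\gamma$, and $\Delta$ is the base formed by the images of $\alpha_7,\alpha_8$.

In type $D_5$ they are $\pm e_i\pm e_j$, $\pm e_i$ and $\frac12(\pm e_6\pm e_7\pm e_8)$, with $6\le i,j\le 8$, $i\ne j$. The dimensions are $1$, $10$ and $16$, and $\Delta=\{e_6,\,e_7-e_6,\,e_8-e_7\}$.

In type $D_4$ they are $\pm e_i\pm e_j$, $\pm e_i$ and $\frac12(\pm e_5\pm e_6\pm e_7\pm e_8)$, with $5\le i,j\le8$, $i\ne j$. The dimensions are $1$, $8$ and $8$, and $\Delta=\{e_6\pm e_5,\,e_7-e_6,\,e_8-e_7\}$.

By inspection, $2\gamma$ is never a restricted root, and
\begin{equation}\label{eq:cone}
\la\gamma,\lambda\ra>0\ \Longrightarrow\ \gamma\text{ is a nonnegative combination of }\Delta .
\end{equation}

Each $\gamma$ determines a Levi subgroup $M_\gamma$ in which $M_0$ is maximal. Let $A_\gamma(s)$ be the global intertwining operator on $M_\gamma$ attached to $\pi$ and a parameter $\mu$ with $\la\gamma,\mu\ra=s$. Put $L_\gamma(s)=L^S(s,\pi,r_\gamma)$. The next lemma uses arguments of Shahidi \cite{Sh} and Kim \cite{Ki}.

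\begin{lem}\label{l:rank1}
\begin{enumerate}
\item For $v\notin S$, the eigenvalues in $r_\gamma$ of the parameter of $\pi_v$ have absolute value less than $q$.
\item $A_\gamma$ is holomorphic at $s=0,2,3,\dots$, and $L_\gamma$ is holomorphic and nonzero at $s=2,3,\dots$.
\item If $\dim r_\gamma\in\{1,10,27\}$, then $A_\gamma$ and $L_\gamma$ have simple poles at $1$. Otherwise both are holomorphic there, and $L_\gamma(1)\ne0$.
\item For $v\notin S$, the parameter of $\pi_v$ is conjugate to its inverse.
\end{enumerate}
\end{lem}

\begin{proof}
If $\dim r_\gamma=1$, then $L_\gamma=\zeta^S$ and (1)--(3) are facts about $SL_2$. Assume $\dim r_\gamma>1$.

In $\operatorname{Re}s\ge0$, the operator $A_\gamma$ and the corresponding Eisenstein series have the same poles. These are simple, real and positive, and the residues are square integrable modulo the center. They occur only if $M_0$ is self-associate in $M_\gamma$ and the nontrivial relative Weyl element fixes $\pi$ \cite[IV.1.11, IV.3]{MW}. The unramified places contribute $L_\gamma(s)/L_\gamma(s+1)$ to the operator and $L_\gamma(s+1)^{-1}$ to the Whittaker coefficient. The factors at $S$ can be made nonzero by using sections supported in the open cell. Hence a pole of $L_\gamma(s)/L_\gamma(s+1)$ is a pole of $A_\gamma$ of at least the same order, and a zero of $L_\gamma(s+1)$ is a pole of the Eisenstein series.

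In particular $L_\gamma$ does not vanish at $1$, and has no nonreal zeros or poles in $\operatorname{Re}s\ge1$. This remains true when $v$ is added to $S$. The Euler factor at $v$ is periodic, so it has no pole in that half plane. This proves (1), and absolute convergence of $L_\gamma$ for $\operatorname{Re}s>2$.

For a split group with connected center, an unramified principal series is irreducible if no root of the dual group takes the value $q$ on its parameter \cite{Ka}. This condition holds when the spherical constituent is generic \cite{Li}. Together with (1), this shows that the representation of $M_\gamma(F_v)$ induced from $\pi_v$ is irreducible for all real $s\ge2$. Suppose $A_\gamma$ had a pole at one such $s$. Then this family would be Hermitian throughout and unitary at one point, hence unitary for all $s\ge 2$. But its spherical function is unbounded for large $s$. So $A_\gamma$ is holomorphic for $s\ge2$, and $L_\gamma$ is holomorphic at $2$.

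In dimensions $10$ and $27$, $L_\gamma$ has a pole at $1$ by (P). Since the poles of $A_\gamma$ are simple, this pole is simple and $L_\gamma(2)\ne0$. The relative Weyl element then fixes $\pi$. This gives (4), because the long elements of $D_6$ and $E_7$ are $-1$. In type $D_4$, (4) is automatic.

In dimension $16$, $M_0$ is not self-associate in $M_\gamma$. So $A_\gamma$ and $L_\gamma(s)/L_\gamma(s+1)$ are holomorphic at $1$. Hence $L_\gamma(1)$ is finite and $L_\gamma(2)\neq0$.

In dimension $8$, pull $\pi$ back to $SO_8$ by the isogeny which makes $r_\gamma$ the standard representation. By \cite[\S\S7, 10]{CKPSS}, a generic cuspidal representation of $SO_8$ lifts to an isobaric sum of unitary cuspidal representations, and its Langlands exponents are less than $\frac12$ at every place. Hence $L_\gamma$ converges absolutely for $\operatorname{Re}s>1$, and the local intertwining integrals converge near $s=1$. By (P), $A_\gamma$ is holomorphic there.
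\end{proof}

\subsection{Proof of theorem \ref{t:res}}
The fundamental characters identify the semisimple classes of $E_6(\C)$ with $\C^6$. The classes equal to their inverses form a linear subspace of dimension $4$. The image of $T_1$ lies in this subspace and is closed of dimension $4$, so it is the whole subspace. Thus $t_v$ exists, by lemma \ref{l:rank1}(4).

For short $x$ the number $t_v^x$ is an eigenvalue in $r_{27}$, which restricts to a sum of representations $r_\gamma$. For any $x$ it is an eigenvalue in some $r_\gamma$ or in the adjoint representation of the dual group of $M_0$. So \eqref{eq:bounds} follows from lemma \ref{l:rank1}(1) and the genericity of $\pi_v$.

Let $E(\phi,\mu)$, $\mu\in\f a_0\otimes\C$, be the Eisenstein series on $G$ attached to $\pi$; by \cite{Lp} we may use smooth sections $\phi$. Its cuspidal constant terms are sums of terms $A(w,\mu)\phi$. Here $A(w,\mu)$ is a product of the operators $A_\gamma(\la\gamma,\mu\ra)$ with $\gamma>0$ and $w\gamma<0$. Put
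$$p(\mu)=\prod_{\gamma\in\Delta}(\la\gamma,\mu\ra-1).$$
By lemma \ref{l:rank1}, $p(\mu)A(w,\mu)$ is holomorphic at $\lambda$, and vanishes there unless $w\Delta<0$. If $w\Delta<0$, then $w\lambda$ is antidominant by \eqref{eq:cone}, so $w\lambda=-\lambda$.

Therefore $pE$ is holomorphic at $\lambda$ \cite[IV.1.9]{MW}, and its value $\vph$ has $-\lambda$ as its only cuspidal exponent, with no logarithmic terms. It is square integrable by Langlands' criterion \cite[I.4.11]{MW}. It satisfies (3), because an automorphic form is determined by its cuspidal components.

The constant term of $E$ along $P$ is a sum of Eisenstein series on $M$, attached to $A(w,\mu)\phi$ for certain $w$ of minimal length in $W_Mw$ \cite[II.1.7]{MW}. The stabilizer of $\lambda$ is $W_M$, so only one such $w$ has $w\lambda=-\lambda$. Call it $w_*$. It inverts exactly the roots in $N$, and only its term survives in $\vph$. For $\phi$ spherical outside $S$, the unramified places contribute to this term the scalar
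$$\lim_{\mu\to\lambda}\ p(\mu)\prod_{\la\gamma,\lambda\ra>0}\frac{L_\gamma(\la\gamma,\mu\ra)}{L_\gamma(\la\gamma,\mu\ra+1)},$$
which is finite and nonzero by lemma \ref{l:rank1}. At $v\in S$, sections supported in $Pw_*^{-1}N$ allow us to prescribe the restriction to $M(F_v)$ of the local intertwining integral.

Up to a character of $M$, we therefore obtain every Eisenstein series on $M$ which is induced from $w_*\pi$ at the parameter $0$ and is spherical outside $S$. In type $E_6$ this means every such vector of $w_*\pi$. Its Whittaker coefficient is a product of Jacquet integrals at $S$, divided by values $L_\gamma(1)$ with $\la\gamma,\lambda\ra=0$. These $r_\gamma$ have dimension $8$ or $16$, so the values are finite. Thus $\vph^{U,f_M}\ne0$ for some $\phi$ which is spherical outside $S$. The space of residues is unitary, and a suitable irreducible summand is the required $\Pi$. \qed

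\section{Preparation for the unramified calculation}\label{s:prep}

In this section only, $G$ is any split adjoint group over a $p$-adic field $k$. Let $(e,2\lambda,f)$ be an $\f{sl}_2$-triple such that $\ad\lambda$ has integer eigenvalues, and let $N=\exp\f g^{\lambda>0}$. Let $H$ be a split semisimple subgroup of the centralizer of the triple, with Borel subgroup $B_H=T_HU_H$. Call a smooth representation of $H(k)$ \emph{nongeneric} if its coinvariants vanish for every generic character of $U_H(k)$. Subquotients inherit this property.

Let $Q$ be a parabolic subgroup, $\chi$ a smooth character of $Q(k)$, and $\mathcal Y$ the variety of conjugates of $Q$. For $Q'\in\mathcal Y(k)$, write $\f u'$ for the nilradical of $\f q'$ and $\chi_{Q'}$ for the transport of $\chi$. Put
$$\mathcal X=\{Q'\in\mathcal Y(k):\ \lambda\in\f q',\ f\in\f u',\ Q'\cap H=B_H\}.$$

\begin{thm}\label{t:local}
Suppose that $\dim G/Q=\dim N+\dim U_H$. Then $\mathcal X$ is finite, and $(\Ind_Q^G\chi)_{N,f}$ has a finite filtration by $H(k)$-modules whose successive quotients are nongeneric, apart from one quotient
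$$\Ind_{B_H}^H(\chi_{Q'}|_{T_H})$$
for each $Q'\in\mathcal X$.
\end{thm}

We use superscripts such as $\f u'^{\,\ge0}$ for the grading by $\lambda$. Recall that $\ad f$ is injective on $\f n$.

\begin{lem}\label{l:orbits}
Under the same hypothesis, $\mathcal X$ is finite, and its points lie in distinct $HN$-orbits. Let $\xi$ be a character of $(NU_H)(k)$ which equals $\psi_f$ on $N$ and is generic on $U_H$. If $\xi$ is trivial on the stabilizer of $Q'\in\mathcal Y(k)$, then the $(HN)(k)$-orbit of $Q'$ meets $\mathcal X$.
\end{lem}

\begin{proof}
Put $d=\dim U_H$, and consider
$$Z=\{(Q',Y):\ Y\in\f u'\cap(f+\f g^{\ge0})\}\subset T^*\mathcal Y .$$
This is a fiber of the moment map of $N$. The group $N$ acts freely on $f+\f g^{\ge0}$, as one sees from terms of lowest degree. So the moment map is a submersion along $Z$, and $Z$ is empty or has pure dimension $2\dim\mathcal Y-\dim N=\dim N+2d$.

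Restricting $(Y,\cdot)$ to $\f h$ defines an $H$-equivariant map $m:Z\to\f h^*$. It is $N$-invariant, since $[\f n,f]+\f n$ is orthogonal to $\f h$. Hence
\begin{equation}\label{eq:dim}
\dim m(Z)\le 2d .
\end{equation}
Suppose that $\lambda\in\f q'$ and $f\in\f u'$. Let $\f s=\f h\cap\f q'$, with annihilator $\f s^\perp\subset\f h^*$. As $\f u'$ is the orthogonal complement of $\f q'$, restriction maps $\f u'^{\,0}$ onto $\f s^\perp$. The points $(Q',f+Y)$ with $Y\in\f u'^{\,0}$ then show that $m(Z)\supset H\cdot\f s^\perp$.

For $Q'\in\mathcal X$, the set $H\cdot\f s^\perp$ is the nilpotent cone, of dimension $2d$. So the part of $Z$ over the $HN$-orbit of $Q'$ has dimension $\dim Z$, and there are finitely many such orbits. The points of such an orbit fixed by $\lambda$ form the $H$-orbit of $Q'$, and only one of them is fixed by $B_H$. This proves the first assertion.

Now let $\xi$ be trivial on the stabilizer of $Q'$. By the Bruhat decomposition we may conjugate by $N(k)$ and assume that $\lambda\in\f q'$. Then $\f q'$ is graded and $f$ is orthogonal to $\f q'\cap\f n$, so $f\in\f u'$. The generic linear form on $\f u_H$ given by $\xi$ vanishes on $\f u_H\cap\f s$, and hence extends to an element of $\f s^\perp$. By Kostant's theorem any such extension is regular. So regular elements are dense in $\f s^\perp$.

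If one of them were not nilpotent, its scalar multiples would meet infinitely many regular orbits. Each of these has dimension $2d$, contradicting \eqref{eq:dim}. So $\f s^\perp$ consists of nilpotent elements. Identify $\f h^*$ with $\f h$. The Killing form vanishes on $\f s^\perp$, so $\f s^\perp$ is an ideal of $\f s$. By the Borel--Tits theorem \cite{BT} there is a parabolic subalgebra $\f p\supset\f s$ whose nilradical $\f p^\perp$ contains $\f s^\perp$. Thus $\f s=\f p$. Its nilradical contains a regular element, so it is a Borel subalgebra, and it is $H(k)$-conjugate to $\f b_H$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:local}]
The induced representation is the space of smooth sections of a line bundle on $\mathcal Y(k)$. The $(HN)(k)$-orbits of the points of $\mathcal X$ are locally closed. So there is a finite filtration of $\mathcal Y(k)$ by invariant open sets in which each of these orbits is a stratum. On any other stratum, every $\xi$ as in lemma \ref{l:orbits} is nontrivial on every stabilizer. By \cite[6.9, 6.15]{BZ}, such a stratum contributes a nongeneric module.

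Let $Q'\in\mathcal X$. The group $HN\cap Q'$ is normalized by $\lambda$, so it equals $B_H\ltimes N'$, where $N'=N\cap Q'$. For a $T_H$-module $E$, let $\wt E$ be the sum of its weights. The map
$$\phi\longmapsto\int_{N'(k)\backslash N(k)}\phi(nh)\psi_f(n)^{-1}\,dn$$
identifies the contribution of the orbit of $Q'$ with the unnormalized induction from $B_H$ of $\chi_{Q'}|\eta|$, where
$$\eta=\tfrac12\wt\f u'+\wt(\f n/\f n').$$
We must show that $2\eta=\wt\f u_H$.

Since $H$ is semisimple, $\wt\f n=0$. Also $\f u'^{\,<0}$ is dual to $\f n/\f n'$. It follows that
$$2\eta=\wt\f u'^{\,\ge0}-\wt\f n',\qquad \dim\f u'^{\,\ge0}-\dim\f n'=\dim G/Q-\dim N=\dim U_H .$$
Consider the complex of $T_H$-modules
$$0\longrightarrow\f n'\xrightarrow{\ \ad f\ }\f u'^{\,\ge0}\longrightarrow\f b_H^\perp\longrightarrow0,$$
whose last map is restriction to $\f h$. It is exact at both ends, and hence in the middle by the dimension count. As $\f b_H^\perp\cong\f u_H$, the theorem follows.
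\end{proof}

\section{Unramified calculation}\label{s:unr}

We return to $E_8$ and the representation $\Pi$ of theorem \ref{t:res}. For $v\notin S$, let $I_v$ be the unramified principal series of $H(F_v)$ with parameter $t_v$. By \eqref{eq:bounds} and \cite{Ka} it is irreducible, and therefore generic.

\begin{thm}\label{t:unr}
For $v\notin S$, the module $(\Pi_v)_{N,f}$ has a finite filtration in which each successive quotient is either nongeneric or isomorphic to $I_v$.
\end{thm}

\begin{proof}
Let $Q$ be a parabolic subgroup with Levi factor $L$. Then $\dim G/Q=108=\dim N+\dim U_H$. Since $t_v$ is trivial on $\Phi_0$, it defines an unramified character $\chi$ of $L(F_v)$. Since $\lambda$ is half the sum of the positive roots of $L$, the representation $\Pi_v$ is the spherical constituent of $\Ind_Q^G\chi$. By theorem \ref{t:local} and exactness, it suffices to identify $\chi_{Q'}|_{T_H}$ for $Q'\in\mathcal X$.

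As $T_H\subset Q'$, the group $Q'\cap L$ is parabolic in $L$. Its nilradical contains the regular element $f$, so it is the unique Borel subgroup of $L$ whose Lie algebra contains $f$. In particular $T\subset Q'$, and $Q'=wQw^{-1}$ with $w\in W$. Both $Q'\cap L$ and $Q'\cap H$ are Borel subgroups, so $w\Phi_0$ meets neither $\Phi_0$ nor $\Psi$.

Norms in $X_H^*$ are integers. Hence every root outside $\Phi_0\cup\Psi$ has a projection of norm $1$. Put $\sigma=2\pr-1$. The quadratic form $\la y,\sigma y\ra$ vanishes on $w\Phi_0$, and therefore on its span. This says that $\sigma$ exchanges the two eigenspaces of $w\sigma w^{-1}$, or that the two involutions anticommute. Then $\sigma$ also anticommutes with $w^{-1}\sigma w$, so the form vanishes on $w^{-1}\f a_H$.

Consequently $\iota=\pr\circ\, w^{-1}$ is a similarity of $\f a_H$ which halves norms. It carries $\Psi$ into $X_H^*$, and so onto the vectors of norm $1$. For $y\in X_H$,
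$$\chi_{Q'}(y(\varpi))=t_v^{w^{-1}y}=t_v^{\iota(y)} .$$
By the last paragraph of section \ref{s:not}, this character induces to $I_v$.
\end{proof}

\section{The Whittaker coefficient of the descent}\label{s:whit}

Put
$$f_2=x_{-\alpha_2}+x_{-\alpha_4}+x_{-\alpha_5}+x_{-\alpha_6},\qquad f'=f+f_2 .$$
By \eqref{eq:beta}, neither $x_{\alpha_1}$ nor $x_{\alpha_3}$ commutes with $f$. So the short simple root vectors of $\f h$ involve $x_{\alpha_6}$ and $x_{\alpha_5}$ with nonzero coefficients, and $\psi_{f_2}$ is a generic character of $U_H$. Thus $\vph^{NU_H,f'}$ is a Whittaker coefficient of the descent of $\vph$.

\begin{thm}\label{t:whit}
There is $\vph\in\Pi$ with $\vph^{NU_H,f'}(1)\ne0$.
\end{thm}

\subsection{A coefficient attached to the orbit $E_6$}

\begin{lem}\label{l:top}
Let $R=\exp\f g^{\lambda+\rho_M>0}$. Then $\vph^{R,f'}\ne0$ for some $\vph\in\Pi$.
\end{lem}

\begin{proof}
We first show that $f'$ is $G(F)$-conjugate to $f_M$. By \eqref{eq:beta}, the roots $\beta_0,\beta_1,\alpha_5,\alpha_4,\alpha_2$ form a chain, and $\alpha_6$ is joined only to $\alpha_5$. They are a base of a subsystem of type $E_6$, and all such subsystems are conjugate. So the sum $f''$ of the six negative root vectors is conjugate to $f_M$. Half the sum of the positive roots of the subsystem is
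$$\nu=8\beta_0+15\beta_1+21\alpha_5+15\alpha_4+8\alpha_2+11\alpha_6 .$$
We have $\la\nu,\beta_2\ra=2$ and $\la\nu,\beta_3\ra=3$, so $f'\in f''+\f g^{\nu\le-2}$. By $\f{sl}_2$-theory this set is a single orbit of $\exp\f g^{\nu<0}$, over $F$.

A Whittaker pair $(y,f_1)$ consists of a rational semisimple element $y$ and an element $f_1\in\f g^{y=-1}$. Its Fourier coefficient is taken against $\psi_{f_1}$ over the group whose Lie algebra is the sum of $\f g^{y>1/2}$ and the centralizer of $f_1$ in $\f g^{y=1/2}$. We use the following consequence of \cite[Theorem C]{GGS} and \cite[Theorem B]{GGKPS}. Suppose that all coefficients of $\vph$ attached to orbits of dimension greater than $\dim Gf_1$ vanish. Then the coefficients of $\vph$ attached to the pairs $(y,f_1)$, as $y$ varies, are either all zero or all nonzero.

The orbit of $f_M$ has dimension $216$. Suppose that $(y,f_1)$ gives a nonzero coefficient on $\Pi$. With $v,Q,\chi$ as in section \ref{s:unr}, the representation $\Ind_Q^G\chi$ then has nonzero coinvariants for $(\exp\f g^{y\ge1},\psi_{f_1})$. By \cite[6.9]{BZ}, $f_1$ is orthogonal to $\f g^{y\ge1}\cap\f q'$ for some conjugate $Q'$ of $Q$. After conjugating $Q'$ by $\exp\f g^{y>0}$ we may assume $y\in\f q'$. Then $f_1\in\f u'$, whence $\dim Gf_1\le2\dim G/Q=216$.

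So the quoted result applies. The coefficient in theorem \ref{t:res}(2) belongs to the pair $(\rho,f_M)$, and $\vph^{R,f'}$ belongs to $(\lambda+\rho_M,f')$.
\end{proof}

\subsection{A family of unipotent groups}\label{ss:family}
Fix $y\in X_H$. For $c\ge0$ put
$$\f r_c=\f g^{\lambda+cy>1/2}+\f h^{y>0},\qquad \f w_c=\f g^{\lambda+cy=1/2},\qquad R_c=\exp\f r_c .$$
Then $R_0=N\exp\f h^{y>0}$. The space $\f r_c+\f w_c$ is a nilpotent Lie algebra, in which $\f r_c$ is an ideal with abelian quotient.

The group $R_c$ changes only at the finitely many \emph{critical} values $c>0$ with $\f w_c\ne0$. As $\lambda$ is integral, $\f w_c=\f w_c^+\oplus\f w_c^-$ according to the sign of $y$. For small $\epsilon>0$ we have $\f r_{c\pm\epsilon}=\f r_c+\f w_c^\pm$. Both summands are isotropic for the form $(f,[Y,Y'])$. Moreover $\f w_c^-\subset\f n$, where $\ad f$ is injective. Therefore
\begin{equation}\label{eq:onto}
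\text{the form }(f,[Y,Y'])\text{ maps }\f w_c^+\text{ onto the dual of }\f w_c^- .
\end{equation}

\subsection{Proof of theorem \ref{t:whit}}
Take $y=\rho_M$ and $0\le c\le1$, so that $R_0=NU_H$ and $R_1=R$. The value $1$ is not critical.

We claim that $f'$ is orthogonal to $[\f r_c+\f w_c,\f r_c]$. For $\lambda+cy$ the elements $f$ and $f_2$ have degrees $-1$ and $-c$, so they are orthogonal to brackets of degree greater than $1$. It remains to consider brackets with $Y\in\f u_H$. Here $[f',Y]=[f_2,Y]$ lies in $\f m^{y\ge0}$, which is orthogonal to $\f r_c+\f w_c$. This proves the claim. For $c<1$, the element $f_2$ is also orthogonal to $[\f w_c,\f w_c]$.

Let $c<1$ be critical, and suppose $\vph^{R_{c+\epsilon},f'}\ne0$. Then $\vph^{R_c,f'}\ne0$. Expand this function along $R_{c-\epsilon}/R_c$. By \eqref{eq:onto}, each extension of $\psi_{f'}$ to $[R_{c-\epsilon}]$ is conjugate to $\psi_{f'}$ under $\exp\f w_c^+(F)$. So every term is a left translate of $\vph^{R_{c-\epsilon},f'}$, which is therefore nonzero. Starting from lemma \ref{l:top}, we arrive at $\vph^{R_0,f'}\ne0$. A right translate of $\vph$ has the required property. \qed

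\section{Constant terms}\label{s:cusp}

\begin{thm}\label{t:cusp}
There is $\vph\in\Pi$ whose descent is cuspidal and has a nonzero Whittaker coefficient.
\end{thm}

Choose $\vph$ as in theorem \ref{t:whit}, and a place $v\notin S$ at which $\vph$ is fixed by a hyperspecial subgroup of $H(F_v)$. In this section coinvariants of $\Pi=\Pi_v\otimes\Pi^v$ are taken at $v$ only. They retain the action of $G(\A^v)$.

\subsection{A Hecke operator}

\begin{lem}\label{l:hecke}
We may choose $\vph$ so that, in addition, its image in $\Pi_{N,f}$ generates an $H(F_v)$-module of finite length, all of whose constituents are isomorphic to $I_v$.
\end{lem}

\begin{proof}
Let $J$ be the module generated by the image of $\vph$. It is a noetherian object of the Iwahori block of $H(F_v)$. The center of this block is identified with the spherical Hecke algebra \cite{Be}. Let $\f m_v$ be the maximal ideal attached to $t_v$. The only irreducible representation in the block killed by $\f m_v$ is $I_v$.

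By theorem \ref{t:unr}, $J$ has a filtration, of length $n$ say, whose quotients are nongeneric or are killed by $\f m_v$. A nongeneric quotient $J'$ satisfies $J'=\f m_vJ'$, since otherwise it would map onto $I_v$. Its Iwahori fixed vectors form a finitely generated module over the center. By Nakayama's lemma, $J'$ is killed by an element of $1+\f m_v^n$.

Let $h$ be the product of these elements. Then $\f m_v^nhJ=0$, so $hJ$ has the stated form. Also $\f m_v^n$ kills the Whittaker coinvariants of $J$, by exactness. Hence replacing $\vph$ by $h*\vph$ does not change $\vph^{NU_H,f'}(1)$.
\end{proof}

\subsection{Exponents}
Let $z\in X_H$, and let $R_c$ be the family of section \ref{ss:family} with $y=z$. For each $c$, the functional $\ell_c(\vph)=\vph^{R_c,f}(1)$ factors through $\Pi_{R_c,f}$, on which $z(\varpi)$ acts. Note that $\ell_0$ is the constant term of the descent along $\exp\f h^{z>0}$.

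\begin{lem}\label{l:exp}
The functional $\ell_0$ vanishes on every generalized eigenspace of $z(\varpi)$ in $\Pi_{R_0,f}$ whose eigenvalue is different from
$|\varpi|^{\la\rho_M,z\ra-\la\lambda,z^+\ra}$.
\end{lem}

\begin{proof}
Say that $\kappa$ controls $\ell_c$ if $\ell_c$ vanishes on the generalized eigenspaces with eigenvalue other than $\kappa$. For large $c$ we have $\f r_c=\f g^{z>0}+\f n^{z=0}$. By theorem \ref{t:res}(3), $|\varpi|^{\la\rho-\lambda,z^+\ra}$ then controls $\ell_c$.

Let $c$ be critical, and suppose that $\kappa$ controls $\ell_{c+\epsilon}$. We show that $\kappa\delta$ controls $\ell_{c-\epsilon}$, where
$$\delta=\bigl|\det\bigl(\Ad z(\varpi)\mid\f w_c^-\bigr)\bigr| .$$
Let $\f w^0\subset\f w_c^+$ be the kernel in \eqref{eq:onto}, and put $R'=\exp(\f r_{c-\epsilon}+\f w^0)$. Then $\psi_f$ is a character of $R'$, and $z$ acts on the vector group $D=R'/R_{c-\epsilon}$ with positive weights.

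Suppose that the image of $\vph$ in $\Pi_{R_{c-\epsilon},f}$ is a generalized eigenvector. After twisting by $\psi_f^{-1}$, this space is a smooth representation of $D(F_v)$. Each vector in it has compact support in the dual group of $D(F_v)$. The image of $\vph$ lies in a finite dimensional subspace stable under $z(\varpi)^{\pm1}$. The union of the supports of the vectors in that subspace is compact and stable under $z(\varpi)^{\pm1}$, so it is contained in $\{0\}$. Thus $D(F_v)$ fixes the image of $\vph$. A nontrivial character of $[D]$ is nontrivial at $v$, so Fourier expansion along $[D]$ gives
$$\ell_{c-\epsilon}(\vph)=\vph^{R',f}(1).$$

The pairing between $\f w_c^+/\f w^0$ and $\f w_c^-$ is perfect. So root exchange \cite[Lemma 7.1]{GRS11} gives
$$\vph^{R',f}(1)=\int_{\f w_c^-(\A)}\ell_{c+\epsilon}(\exp(Y)\vph)\,dY
=\int_{\f w_c^-(\A^v)}\ell_{c+\epsilon}\bigl(\exp(Y)j(\vph)\bigr)\,dY .$$
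The first integrand is a Schwartz function. In the second, $j(\vph)$ is the integral over $Y\in\f w_c^-(F_v)$ of the class of $\exp(Y)\vph$ in $\Pi_{R_{c+\epsilon},f}$; this class vanishes for $Y$ outside a compact set. The map $j$ factors through $\Pi_{R',f}$, and a change of variables gives
$$j(z(\varpi)\vph)=\delta\, z(\varpi)j(\vph).$$
If the eigenvalue of $\vph$ is not $\kappa\delta$, then $\exp(Y)j(\vph)$ lies in a generalized eigenspace with eigenvalue other than $\kappa$, and the integral vanishes. This completes the inductive step.

The sum of the spaces $\f w_c^-$ over all critical $c$ is $\f n^{z<0}$. Let $a$ be the trace of $z$ on $\f n^{z>0}$. As $z$ commutes with the triple $(e,2\lambda,f)$, its trace on $\f g^{\lambda<0}\cap\f g^{z>0}$ is also $a$. By duality its trace on $\f n^{z<0}$ is $-a$. Finally
$$\la\rho,z^+\ra=\tfrac12\operatorname{tr}(z\mid\f g^{z>0})=\tfrac12\operatorname{tr}(z\mid\f m^{z>0})+a .$$
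We only state and use the lemma for $z$ dominant for $H$, and hence for $M$, in which case the first term on the right is $\la\rho_M,z\ra$. Multiplying the factors $\delta$ gives the result.
\end{proof}

\subsection{Proof of theorem \ref{t:cusp}}
Take $\vph$ as in lemma \ref{l:hecke}. Its translates by $H(\A)$ share the finite length property. So it suffices to prove that this property implies $\ell_0(\vph)=0$ for each fundamental coweight $z$ of $H$.

Write $\omega_i'$ for the fundamental weights of $E_6$. The four coweights are listed below. In each case $z^+$ is the only dominant element of $X$ with the given norm.
$$\begin{array}{c|ccccc}
z&\la z,z\ra&z^+&\la\lambda,z^+\ra&\la\rho_M,z\ra&\la\rho_H,z\ra\\ \hline
\omega_2'&2&\omega_8&5&11&8\\
\omega_4'&6&\omega_7&9&21&15\\
\omega_3'+\omega_5'&12&\omega_6&12&30&21\\
\omega_1'+\omega_6'&4&\omega_1&6&16&11
\end{array}$$
The image of $\vph$ in $\Pi_{R_0,f}$ is a sum of generalized eigenvectors of $z(\varpi)$. Their eigenvalues occur in a Jacquet module of $I_v$, so they have the form
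$$|\varpi|^{\la\rho_H,z\ra}\,t_v^x,\qquad x=\iota(wz),\quad w\in W(F_4).$$
By lemma \ref{l:exp} and the table, $\ell_0(\vph)\ne0$ would force $t_v^x$ to equal
$$q^2,\qquad q^3,\qquad q^3,\qquad q$$
for some such $x$, in the four cases respectively.

In the lattice $D_4$, vectors of norm $2$, $6$ and $12$ are sums of one, two and three roots. So in the first three cases $x$ is a sum of that many short roots of $F_4(\C)$, and \eqref{eq:bounds} gives $|t_v^x|<q$, $q^2$, $q^3$ respectively. In the last case $x$ is a long root, and \eqref{eq:bounds} gives $t_v^x\ne q$. Hence $\ell_0(\vph)=0$ in every case. \qed

\section{Application}\label{s:app}

For $\vph\in\Pi$ and a cusp form $\vph'$ on $H(\A)$, define the period
$$\mathcal P(\vph,\vph')=\int_{[H]}\vph^{N,f}(h)\,\overline{\vph'(h)}\,dh .$$

\begin{thm}\label{t:main}
Let $\pi$ be a generic cuspidal representation of the split adjoint group of type $E_6$, $D_5$ or $D_4$ which satisfies {\rm(P)}. Then $\mathcal P$ is nonzero on $\Pi\times\tau$ for some generic cuspidal representation $\tau$ of $F_4(\A)$. For every such $\tau$ and every $v\notin S$, the representation $\tau_v$ is unramified with Satake parameter $t_v$.
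\end{thm}

\begin{proof}
The descent in theorem \ref{t:cusp} is cuspidal and of uniform moderate growth. So it is rapidly decreasing \cite[I.2]{MW}, and lies in the cuspidal part of $L^2([H])$. Its Whittaker coefficient is nonzero, so the same is true of its projection to some irreducible summand $\tau$. This proves the first assertion.

If $\mathcal P$ is nonzero on $\Pi\times\tau$, then $\tau_v$ is a quotient of $(\Pi_v)_{N,f}$. If $\tau$ is generic, then $\tau_v\cong I_v$ by theorem \ref{t:unr}.
\end{proof}

The restriction of $r_{27}$ to $F_4(\C)$ is $1\oplus r_{26}$.

\begin{thm}\label{t:E6}
Let $\pi$ be a generic cuspidal representation of the split adjoint group of type $E_6$. The following are equivalent.
\begin{enumerate}
\item $L^S(s,\pi,r_{27})$ has a pole at $s=1$.
\item $\pi$ is a weak lift of a generic cuspidal representation $\tau$ of $F_4(\A)$ such that $L^S(s,\tau,r_{26})$ does not vanish at $s=1$.
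\end{enumerate}
\end{thm}

\begin{proof}
The proof of lemma \ref{l:rank1}(1) does not use (P), and shows that (1) is unaffected by enlarging $S$. If $\pi$ is a weak lift of $\tau$, then for large $S$
$$L^S(s,\pi,r_{27})=\zeta^S(s)L^S(s,\tau,r_{26}).$$
This continues the last factor meromorphically, and shows that (2) implies (1). Conversely, (1) yields $\tau$ by theorem \ref{t:main}, and the same identity gives the nonvanishing.
\end{proof}

\begin{rem}
One expects the nonvanishing condition in {\rm(2)} to hold for every generic cuspidal $\tau$. We do not prove this.
\end{rem}

\section{Liftings from $PGSp_8$ and $PGSO_8$}\label{s:sp8}

The subgroup $Spin_9(\C)\subset F_4(\C)$ is the centralizer of an involution, so $PGSp_8$ is an elliptic endoscopic group of $F_4$. All orthogonal groups below are split.

\begin{thm}
Every generic cuspidal representation $\pi$ of $PGSp_8(\A)$ or $PGSO_8(\A)$ has a weak lift to an automorphic representation of $F_4(\A)$, relative to
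$$Spin_8(\C)\subset Spin_9(\C)\subset F_4(\C).$$
For $PGSp_8$, the lift can be taken generic and cuspidal if the partial $L$-function of degree $9$ has no pole at $1$. For $PGSO_8$, this can be done if none of the three of degree $8$ has a pole at $1$.
\end{thm}

\begin{proof}
We use two facts from \cite{GRS97} about theta lifts of generic cuspidal representations.
\begin{enumerate}
\item[(a)] A representation of $Sp_{2n}$ has a nonzero generic cuspidal lift to $SO_{2n}$ if its partial standard $L$-function has a pole at $1$, and to $SO_{2n+2}$ otherwise.
\item[(b)] A representation of $SO_{2n}$ whose partial standard $L$-function has a pole at $1$ has a nonzero generic cuspidal lift to $Sp_{2n-2}$.
\end{enumerate}
Nonvanishing, genericity and cuspidality can be tested on the isometry groups, so these statements hold for the similitude groups as well. For trivial central characters, Satake parameters correspond under the embeddings $Spin_m(\C)\subset Spin_{m+1}(\C)$; see \cite{Ra} and, for similitudes, \cite[\S3]{CG}.

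Under $Spin_{10}(\C)$ we have $r_{27}=1\oplus10\oplus16$. The subgroup $Spin_9(\C)$ fixes a vector $(1,x,0)$ with $x$ anisotropic, on which the invariant cubic form is nonzero. Hence the embeddings of $Spin_9(\C)$ in $E_6(\C)$ through $Spin_{10}(\C)$ and through $F_4(\C)$ are conjugate. So in types $D_4$ and $D_5$ we may take for $t_v$ the image in $F_4(\C)$ of the parameter in $Spin_8(\C)$ or $Spin_9(\C)$.

Let $\pi$ be a representation of $PGSO_8$. If it satisfies (P), apply theorem \ref{t:main}. Otherwise one of its $L$-functions of degree $8$ has a pole. Triality is induced by conjugation in $F_4(\C)$, so we may assume that this is the standard one. By (b), $\pi$ is then a weak lift of a cuspidal representation $\pi'$ of $PGSp_6$. Now $F_4$ has a Levi subgroup with adjoint group $PGSp_6$, and the derived group of its dual is $Spin_7(\C)\subset Spin_9(\C)$. An irreducible constituent of the representation induced from $\pi'$ is automorphic \cite{La}, and is the required lift.

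Let $\pi$ be a representation of $PGSp_8$. If its standard $L$-function has a pole at $1$, then (a) reduces us to the previous case. Otherwise (a) gives a generic cuspidal representation $\pi'$ of $PGSO_{10}$ with
$$L^S(s,\pi',St)=\zeta^S(s)L^S(s,\pi,St).$$
The last factor is nonzero at $1$, by the Whittaker coefficient argument in the proof of lemma \ref{l:rank1}, applied to $GL_1\times Sp_8\subset Sp_{10}$. So $\pi'$ satisfies (P), and theorem \ref{t:main} gives a generic cuspidal lift.
\end{proof}

\end{document}
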